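\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\proofend}{\hfill $\Box$\medskip}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}

\title{Completeness of resonant states for resonators without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The resonant states, or quasinormal modes, of a penetrable body are expected to be complete inside the body. This is known in dimension one and for balls, where the variables separate. We prove completeness, in the sense of density, for the Helmholtz and the Maxwell equations in smooth strictly convex bodies of any index greater than one. For the Helmholtz equation in odd dimensions, we also treat non-trapping Lipschitz bodies of large index. The proofs rest on a priori estimates for a Cauchy problem which couples an interior and an outgoing solution along one curve below the real axis.
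\end{abstract}

\tableofcontents

\section{Introduction}

Consider a bounded Lipschitz domain $\Omega\subset\mR^d$, $d\ge2$, with connected exterior, boundary $\Gamma$, and outward unit normal $\nu$. Let $\Sigma$ be a measurable function on $\mR^d$ such that, for some $\Lambda\ge1$,
\begin{equation}\label{sigma}
\Lambda^{-1}\le\Sigma\le\Lambda\ \text{ in }\Omega\quad\text{and}\quad\Sigma=1\ \text{ in }\mR^d\setminus\bar\Omega .
\end{equation}
Values of $\Sigma$ on $\Gamma$ are always taken from inside. Set $P=\Sigma^{-1}P_0$, where
\[
P_0=-\Delta\quad\text{(Helmholtz case)}\qquad\text{or}\qquad P_0=\curl\curl,\ d=3\quad\text{(Maxwell case)}.
\]
The operator $P$ is self-adjoint for the scalar product $\langle f,g\rangle_\Sigma=\int\Sigma f\cdot\bar g$. Its resolvent $R(\lambda)=(P-\lambda^2)^{-1}:L^2_{comp}\to L^2_{loc}$ extends meromorphically from $\Im\lambda>0$ to $\mC\setminus(-i[0,\infty))$, and to $\mC$ in the Helmholtz case with $d$ odd. The poles are called resonances. The (generalized) resonant states at a resonance are the elements of the ranges of the coefficients in the singular part of $R$. At a simple pole $\lambda$, they are the outgoing solutions of $Pu=\lambda^2u$. For $Z\subset\mC$, we denote by $\cR(Z)$ the linear span of the restrictions to $\Omega$ of the resonant states whose resonances lie in $Z$.

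\medskip
Resonant states replace normal modes for a system which radiates, and they are a basic computational tool in optics. The first question about them is whether they are complete inside the resonator. It goes back at least to the singularity expansion method of the seventies, see Ramm \cite{Ramm}. Completeness is well understood in dimension one, see, e.g., Leung, Liu, and Young \cite{LLY} and Cox and Zuazua \cite{CZ}. Dielectric balls were treated by Leung and Pang \cite{LP}. For other shapes it is commonly assumed. The review of Sauvan, Wu, Zarouf, Muljarov, and Lalanne \cite[Sections 2.3 and 2.4]{Sauvan}, which formulates the question through pole expansions, lists proofs for slabs and spheres and notes that one is missing for general geometries.

More is known about the resonances themselves. For strictly convex transparent obstacles, Popov and Vodev \cite{PV} found resonances converging to the real axis. Cardoso, Popov, and Vodev \cite{CPV1,CPV2} obtained resonance free regions and a Weyl law in a strip, and Galkowski \cite{Gal} sharpened these regions. Resonances of high contrast bodies were studied by Li and Sini \cite{LS}, and Maxwell resonances of balls by Waters \cite{Waters}. We know of no completeness theorem for a medium \eqref{sigma} in dimension $d\ge2$ which does not rely on separation of variables.

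\medskip
In this paper we prove such theorems. We call $\Omega$ strictly convex if $\Gamma$ is smooth with positive principal curvatures. Given $0<\alpha<1/3$ and $\tau_0>0$, set
\begin{equation}\label{Z}
Z=\big\{\lambda\in\mC;\ |\Re\lambda|\ge\tau_0,\ |\Im\lambda|\le|\Re\lambda|^\alpha\big\}.
\end{equation}
We begin with the Helmholtz case.

\begin{theorem}\label{thm1}
Assume that $\Omega$ is strictly convex and that, near $\Gamma$, $\Sigma|_\Omega$ is smooth up to the boundary. Let $Z$ be given by \eqref{Z}.
\begin{enumerate}
\item[i)] If $\Sigma>1$ on $\Gamma$, then $\cR(Z)$ is dense in $L^2(\Omega)$.
\item[ii)] If $\Sigma<1$ on $\Gamma$, then $\cR(Z)$ is dense in $L^2(\Omega')$ for every open $\Omega'\subset\subset\Omega$.
\end{enumerate}
\end{theorem}

The contrast on $\Gamma$ may be arbitrarily small. Away from $\Gamma$, $\Sigma$ is only measurable and $\Sigma-1$ may change sign. Since $\tau_0$ is arbitrary, any finite number of resonances can be discarded. The theorem holds in even dimensions too, so the branch cut is not needed for density.

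\medskip
The second result concerns a homogeneous dielectric body in the Maxwell case.

\begin{theorem}\label{thm2}
Assume that $\Omega\subset\mR^3$ is strictly convex and that $\Sigma=\eps$ in $\Omega$ for some constant $\eps>1$. Let $Z$ be given by \eqref{Z}. The closure of $\cR(Z)$ in $[L^2(\Omega)]^3$ is
\[
\big\{E\in[L^2(\Omega)]^3;\ \dive E=0\text{ in }\Omega\big\}.
\]
\end{theorem}

Resonant states are divergence free in $\Omega$, so this space is the largest possible.

\medskip
For a large index, neither convexity nor smoothness is needed. Let $R_D(\lambda)$ be the continued resolvent of the Dirichlet Laplacian in $\mR^d\setminus\bar\Omega$, with $d$ odd. We say that $\Omega$ is non-trapping if, for some open ball $\cB\supset\bar\Omega$ and some $\sigma,C>0$,
\begin{equation}\label{NT}
\|R_D(\lambda)\|_{L^2(\cB\setminus\Omega)\to L^2(\cB\setminus\Omega)}\le C|\lambda|^{-1}\quad\text{for }\Im\lambda=-\sigma .
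\end{equation}

\begin{theorem}\label{thm3}
Consider the Helmholtz case with $d\ge3$ odd, and assume \eqref{NT}. Let $\Sigma_0$ be a measurable function on $\Omega$ which lies between two positive constants and is Lipschitz near $\Gamma$. There exists $n_0$ such that if $\Sigma=n\Sigma_0$ in $\Omega$ with $n\ge n_0$, then $\cR(\{|\Im\lambda|\le\sigma\})$ is dense in $L^2(\Omega)$.
\end{theorem}

Condition \eqref{NT} for small $\sigma$ follows from the same bound on the real axis, by Vodev's resolvent identity \cite{Vodev14}. It therefore holds for smooth obstacles which trap no ray \cite[Section 4.6]{DZ} and for star-shaped Lipschitz domains in $\mR^3$ \cite{CM}. Cubes and finite cylinders are examples.

\medskip
Completeness always means density here. We make no claim on the convergence of the pole expansion of $R(\lambda)$. Non-convex bodies of small contrast, and bodies with a trapping exterior, remain open.

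\medskip
Let us explain the proofs. If $f$ annihilates the resonant states, then $R(\lambda)f$ has no poles. The classical method of Keldysh and Agmon \cite{Keldysh,Agmon}, used for transmission eigenfunctions in \cite{NN2}, would now ask for resolvent bounds on rays going deep into the lower half plane. No such bounds are available. We use instead the idea by which H-M.~Nguyen and Q-H.~Nguyen \cite{NN} proved the discreteness of transmission eigenvalues. Consider two solutions of different equations with the same Cauchy data. If the frequency has a large imaginary part, they decay exponentially away from $\Gamma$. A contrast near $\Gamma$ then gives an a priori estimate, by multipliers or by a Fourier computation in a half space.

In our problem the second solution is outgoing and grows exponentially. For convex $\Omega$, it becomes a decaying solution after the normal variable is rotated into the complex domain, as in Harg\'e and Lebeau \cite{HL} and Sj\"ostrand and Zworski \cite{SZ}. The approach of \cite{NN} then bounds $R(\lambda)$ on the lower boundary of $Z$. Since this curve is close to the real axis, glancing directions need a separate treatment, for which we follow Vodev \cite{Vodev18}. In the Helmholtz case this step is close to the resonance free regions of \cite{CPV1,CPV2,Gal}.

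The main new point is that one curve suffices. Exponential decay, the maximum principle, and a coercivity identity show that $f$ belongs to the domain of $P$. The annihilator of $\cR(Z)$ is thus a closed invariant space on which $P$ is bounded. We conclude as in the compactness-uniqueness argument of Bardos, Lebeau, and Rauch \cite{BLR}. For Theorem~\ref{thm3}, only multipliers are used, and the conclusion comes from moving the contour in Stone's formula.

\medskip
Section~\ref{sect-red} contains the reduction to one curve. Sections~\ref{sect-H}, \ref{sect-M}, and \ref{sect-large} prove Theorems~\ref{thm1}, \ref{thm2}, and \ref{thm3}, in this order.

\section{Reduction to an estimate on one curve}\label{sect-red}

This section covers both the Helmholtz and the Maxwell cases. Functions on $\Omega$ are extended by zero, and $m=\Sigma-1$. Let $G(\lambda)$ be the continuation of $(-\Delta-\lambda^2)^{-1}$. The resolvent of $P_0$ is $R_0(\lambda)=G(\lambda)$ in the Helmholtz case and $R_0(\lambda)=(I+\lambda^{-2}\nabla\dive)G(\lambda)$ in the Maxwell case. We have
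\begin{equation}\label{LS}
R(\lambda)f=R_0(\lambda)\big(\Sigma f+\lambda^2mR(\lambda)f\big).
\end{equation}
Hence $R(\lambda)f=T(\lambda)^{-1}R_0(\lambda)\Sigma f$ in $\Omega$, where $T(\lambda)=I-\lambda^2R_0(\lambda)m$ acts on $L^2(\Omega)$. For $\Im\lambda>0$, $T(\lambda)^{-1}=I+\lambda^2R(\lambda)\Sigma^{-1}m$. Since $G(\lambda)-G(i)$ gains four derivatives, $T(\lambda)-T(i)$ maps $L^2(\Omega)$ into $H^2(\Omega)$. Therefore
\begin{equation}\label{Schatten}
T(i)^{-1}T(\lambda)=I+S(\lambda),\qquad\|S(\lambda)\|_d\le C|\lambda|^Ce^{C|\Im\lambda|}\quad\text{for }|\lambda|\ge1,
\end{equation}
where $\|\cdot\|_d$ is the Schatten norm of order $d$. By the analytic Fredholm theorem, this also gives the continuation of $R$.

For $Z\subset\mC$, define the closed space
\[
\cN(Z)=\Big\{f\in L^2(\Omega);\ \int_\Omega\Sigma f\cdot u=0\text{ for all }u\in\cR(Z)\Big\}.
\]
The identity $\int\Sigma R(\lambda)f\cdot g=\int\Sigma f\cdot R(\lambda)g$ passes to the Laurent coefficients. Thus, for $f\in L^2(\Omega)$,
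\begin{equation}\label{nopole}
f\in\cN(Z)\quad\text{if and only if}\quad R(\lambda)f\text{ has no pole in }Z.
\end{equation}

We first need a maximum principle.

\begin{lemma}\label{lem-PL}
Let $Z$ be given by \eqref{Z}, or let $Z=\{|\Im\lambda|\le\sigma\}$ in the Helmholtz case with $d$ odd. Let $f\in\cN(Z)$. If $\|R(\lambda)f\|_{L^2(\Omega)}$ is polynomially bounded on the lower boundary of $Z$, then it is polynomially bounded in $Z$.
\end{lemma}

\noindent{\bf Proof.} We treat $Z_+=Z\cap\{\Re\lambda\ge\tau_1\}$ with $\tau_1$ large; negative real parts are handled in the same way. On the upper boundary, a polynomial bound is given by the spectral theorem. For large $N$, the function
\[
\phi(\lambda)=\max\big\{0,\ \log\|R(\lambda)f\|_{L^2(\Omega)}-N\log|\lambda|\big\}
\]
thus vanishes on $\partial Z_+$, and its extension by zero outside $Z_+$ is subharmonic in $\mC$.

Let $\sigma$ be the half width of $Z$ at $\Re\lambda=\tau$, and let $U_\tau$ be the disc of center $\tau+i\sigma$ and radius $3\sigma$. Let $\cD=\det_d(I+S)$ be the regularized determinant. Carleman's inequalities \cite[Section XI.9]{DS} state that $|\cD|$ and $|\cD|\,\|(I+S)^{-1}\|$ are at most $\exp(C+C\|S\|_d^d)$. By \eqref{Schatten}, with $M=\exp(C\tau^{1/3})$,
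\[
\log|\cD|\le M\quad\text{and}\quad\phi\le M+\big|\log|\cD|\big|\quad\text{in }U_\tau .
\]
At the center of $U_\tau$, $\|(I+S)^{-1}\|\le\tau^C$. There the eigenvalues $\mu_j$ of $S$ satisfy $|1+\mu_j|\ge\tau^{-C}$ and $\sum|\mu_j|^d\le\|S\|_d^d$. The product formula for $\cD$ gives $\log|\cD|\ge-M$ at the center, after increasing $C$. As $\log|\cD|$ is subharmonic, the mean of $\big|\log|\cD|\big|$ over $U_\tau$ is at most $3M$. The mean value inequality on discs of radius $\sigma$ now yields $\phi(\lambda)\le CM$ for $\lambda\in Z_+$ with $\Re\lambda=\tau$.

On the other hand, $\Re e^{\sqrt\lambda}\ge\frac12e^{\sqrt\tau}$ in $Z_+$. The maximum principle gives $\phi\le\eta\,\Re e^{\sqrt\lambda}$ in $Z_+$ for every $\eta>0$. Hence $\phi=0$. \proofend

The next lemma is the form of the exponential decay \cite[Lemma 2]{NN} suited to frequencies near the real axis. We write $d_\Gamma$ for the distance to $\Gamma$. In the Maxwell case, $\nabla v$ and $\nabla w$ stand for $\curl v$ and $\curl w$ in the next two lemmas.

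\begin{lemma}\label{lem-decay}
There exist $c,C>0$ depending only on $\Lambda$ such that if $v,\nabla v\in L^2(\Omega)$ and $Pv=\lambda^2v$ in $\Omega$, then $\|e^{c|\Im\lambda|d_\Gamma}v\|_{L^2(\Omega)}\le C\|v\|_{L^2(\Omega)}$.
\end{lemma}

\noindent{\bf Proof.} We may assume $\sigma=|\Im\lambda|>0$. Set $\varphi=e^{c\sigma d_\Gamma}-1$. Test the equation with $\bar\lambda\Sigma\varphi^2\bar v$ and take the imaginary part:
\[
\sigma\int_\Omega\varphi^2\big(|\nabla v|^2+|\lambda|^2\Sigma|v|^2\big)\le2|\lambda|\int_\Omega\varphi|\nabla\varphi||\nabla v||v| .
\]
Hence $\sigma^2\int\Sigma\varphi^2|v|^2\le\int|\nabla\varphi|^2|v|^2\le2c^2\sigma^2\int(\varphi^2+1)|v|^2$. It remains to take $c$ small. \proofend

When $\Sigma>1$ on $\Gamma$, smallness in the interior propagates up to the boundary. The proof ends with an identity for the difference of two solutions, in the manner of \cite[Lemma 1]{NN}.

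\begin{lemma}\label{lem-bdry}
Assume the hypotheses of Theorem~\ref{thm1} i) or of Theorem~\ref{thm2}. For $\lambda=\tau\pm i$ and $\tau\to+\infty$, let $v=v_\lambda$ solve $Pv=\lambda^2v$ in $\mR^d$. If $v$ is polynomially bounded in $L^2_{loc}(\mR^d)$ and is $O(\tau^{-\infty})$ in $L^2_{loc}(\Omega)$, then $\|v\|_{L^2(\Omega)}=O(\tau^{-\infty})$.
\end{lemma}

\noindent{\bf Proof.} In both cases $(\Delta+\lambda^2\Sigma)v=0$ in $\Omega$. Fix $1<\rho<\min_\Gamma\sqrt\Sigma$. We claim that
\begin{equation}\label{lowfreq}
\int_\Omega mv\,e^{-i\tau x\cdot\eta}\,dx=O(\tau^{-\infty})\quad\text{uniformly for }|\eta|\le\rho .
\end{equation}
Let $\eta_T$ be the tangential part of $\eta$. The non-characteristic problems
\[
|\nabla\varphi_\pm|^2=\Sigma,\qquad\varphi_\pm=-x\cdot\eta\ \text{ and }\ \partial_\nu\varphi_\pm=\pm\sqrt{\Sigma-|\eta_T|^2}\ \text{ on }\Gamma,
\]
have smooth real solutions in an interior collar of $\Gamma$ which is independent of $\eta$. Given $N$, geometrical optics provides in this collar a function
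\[
\psi=a_0e^{-i\tau x\cdot\eta}+a_+e^{i\tau\varphi_+}+a_-e^{i\tau\varphi_-}\quad\text{with}\quad(\Delta+\lambda^2\Sigma)\psi=me^{-i\tau x\cdot\eta}+O(\tau^{-N}),
\]
whose Cauchy data are $O(\tau^{-N-2})$ in $C^2(\Gamma)$. Indeed, take amplitudes which are polynomials in $\tau^{-1}$. The coefficients of $a_0$ are obtained successively by division by $\Sigma-|\eta|^2>0$. Those of $a_\pm$ solve transport equations. Since $\partial_\nu\varphi_+\neq\partial_\nu\varphi_-$, their values on $\Gamma$ can be chosen at each order to cancel both Cauchy data.

After a correction of size $O(\tau^{-N-2})$ in $C^2$, the Cauchy data vanish. If $\theta$ is a cutoff in the collar equal to 1 near $\Gamma$, then $\theta\psi\in H^2_0(\Omega)$, and so $\int_\Omega v\,(\Delta+\lambda^2\Sigma)(\theta\psi)=0$. The terms supported away from $\Gamma$ are $O(\tau^{-\infty})$. Since $N$ is arbitrary, \eqref{lowfreq} follows.

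Let $w\in L^2(\mR^d)$ solve $(P_0-\lambda^2)w=\lambda^2mv$, and set $v_0=v-w$. Then $(\Delta+\lambda^2)v_0=0$ in $\mR^d$, and $v_0$ is polynomially bounded in $L^2_{loc}$. Take $\chi\in C_c^\infty$ equal to 1 on $\bar\Omega$. By semiclassical ellipticity, the Fourier transform of $\chi v_0$ is $O(\tau^{-\infty})$ in $L^2(\{|\xi|\ge\rho\tau\})$. Plancherel's theorem and \eqref{lowfreq} give $\int mv\cdot\bar v_0=O(\tau^{-\infty})$. Testing the equation of $w$ with $\bar w$, we also have
\[
\int_\Omega mv\cdot\bar v_0=\int_\Omega m|v|^2+\int_{\mR^d}|w|^2-\lambda^{-2}\int_{\mR^d}|\nabla w|^2 .
\]
Since $|\Im\lambda^{-2}|\ge\tau^{-3}$, the imaginary part shows that $\|\nabla w\|_{L^2}=O(\tau^{-\infty})$. The real part then gives $\int m|v|^2\le O(\tau^{-\infty})$. This suffices, because $m\ge c>0$ in $\Omega$ near $\Gamma$. \proofend

These lemmas combine into the following criterion.

\begin{proposition}\label{pro-red}
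Let $Z$ be given by \eqref{Z}. Assume that, for some $N$ and all large $\tau$,
\begin{equation}\label{curve}
\|R(\tau-i\tau^\alpha)\|_{L^2(\Omega)\to L^2(\Omega)}\le\tau^N .
\end{equation}
Let $X=\{f\in\cN(Z);\ \supp f\subset\overline{\Omega'}\}$ with $\Omega'\subset\subset\Omega$. Under the hypotheses of Theorem~\ref{thm1} i) or of Theorem~\ref{thm2}, one may also take $X=\cN(Z)$. Then $X$ is contained in the domain of $P$, and $P$ is a bounded operator from $X$ to $X$.
\end{proposition}

\noindent{\bf Proof.} Let $f\in X$ and set $v(\lambda)=R(\lambda)f-R(-\lambda)f$. This function is holomorphic near $Z$ and solves $Pv=\lambda^2v$ in $\mR^d$. By complex conjugation, \eqref{curve} also holds at $-\tau-i\tau^\alpha$. Lemma~\ref{lem-PL} shows that $\|v\|_{L^2(\Omega)}$ is polynomially bounded in $Z$. By Lemma~\ref{lem-decay}, $v=O(|\lambda|^{-\infty})$ in $L^2_{loc}(\Omega)$ for $\lambda\in\partial Z$. The Phragm\'en--Lindel\"of principle, applied to $\lambda^jv$ for each $j$, extends this to $\lambda\in Z$.

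For the second choice of $X$, note that $v(\tau\pm i)$ is polynomially bounded in $L^2_{loc}(\mR^d)$ by \eqref{LS}. Lemma~\ref{lem-bdry} and the Phragm\'en--Lindel\"of principle in a half strip give $\|v(\tau)\|_{L^2(\Omega)}=O(\tau^{-\infty})$.

For both choices, $\langle v(\tau),f\rangle_\Sigma=O(\tau^{-\infty})$. By Stone's formula, the spectral measure of $f$ for $\sqrt P$ equals $(\pi i)^{-1}\langle v(\tau),f\rangle_\Sigma\,\tau\,d\tau$ on $(\tau_0,\infty)$. Hence $f$ is in the domain of $P$. Moreover, $\supp Pf\subset\supp f$ and $R(\lambda)Pf=f+\lambda^2R(\lambda)f$. Thus $Pf\in X$ by \eqref{nopole}. The closed graph theorem ends the proof. \proofend

\section{On the case of a convex body for the Helmholtz equation - Proof of Theorem~\ref{thm1}}\label{sect-H}

In this section $\Omega$ is strictly convex and $\Sigma|_\Omega$ is smooth near $\Gamma$. We find one relation between the Cauchy data of an interior solution and another one for an outgoing solution. The contrast makes them incompatible, and this gives \eqref{curve}.

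For large $\tau$, set
\[
h=1/\tau,\qquad\sigma=\tau^\alpha,\qquad\lambda=\tau-i\sigma,\qquad z=h\lambda=1-ih\sigma .
\]
We use the standard semiclassical calculus on $\Gamma$ \cite[Chapter 14]{Zworski}, with quantization $\Op$. Let $L=-h^2\Delta_\Gamma$, with principal symbol $r=|\xi|^2$, and denote
\[
|g|_s=\|(1+L)^{s/2}g\|_{L^2(\Gamma)},\qquad[u]=|u|_{1/2}+|h\partial_\nu u|_{-1/2}.
\]
The signs $-$ and $+$ refer to the interior and the exterior. With $\Sigma_-=\Sigma|_\Gamma$, $\Sigma_+=1$, and principal square roots, define
\[
\kappa_\pm=i\sqrt{z^2\Sigma_\pm-r}\ \text{ if }r<\Sigma_\pm,\qquad\kappa_\pm=\mp\sqrt{r-z^2\Sigma_\pm}\ \text{ if }r\ge\Sigma_\pm .
\]
Fix $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal to 1 on $[-1,1]$. For small $\delta>0$, put
\[
\kappa_\pm^\delta=\big(1-\chi_0((r-\Sigma_\pm)/\delta^2)\big)\kappa_\pm .
\]
These are symbols of order one, uniformly in $h$. We always take $h$ small in terms of $\delta$; in particular $h\sigma\ll\delta^2$. Constants $C$ depend neither on $h$ nor on $\delta$, while $C_\delta$ may depend on $\delta$. We will prove that
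\begin{equation}\label{A}
\big|h\partial_\nu u-\Op(\kappa_\pm^\delta)u\big|_{-1/2}\le C\delta^{1/2}[u],
\end{equation}
and that, for each fixed $\chi\in C_c^\infty((-\infty,\min\Sigma_\pm))$,
\begin{equation}\label{B}
\big|\chi(L)h\partial_\nu u-\Op(\chi(r)\kappa_\pm)u\big|_0\le Ch[u].
\end{equation}
The sharper estimate \eqref{B} is needed only in Section~\ref{sect-M}.

The interior statement is a variant of \cite[Theorem 1.2 and Proposition 4.1]{Vodev18}. We give a proof by multipliers, which uses regularity of $\Sigma$ only near $\Gamma$.

\begin{lemma}\label{lem-int}
Let $u\in H^1(\Omega)$ solve $(\Delta+\lambda^2\Sigma)u=0$ in $\Omega$ and be smooth up to the boundary near $\Gamma$. Then \eqref{A} and \eqref{B} hold with the sign $-$, and
\begin{equation}\label{energy}
M:=\|u\|_{L^2(\Omega)}+\|h\nabla u\|_{L^2(\Omega)}\le C\sigma^{-1/2}[u].
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Estimate \eqref{energy} follows from the imaginary and the real parts of
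\[
\int_\Omega|h\nabla u|^2-z^2\Sigma|u|^2=h\int_\Gamma h\partial_\nu u\,\bar u .
\]
Use the coordinates $x=y-s\nu(y)$, with $y\in\Gamma$ and $0\le s<s_0$. Let $D=h\partial_s$, let $\|\cdot\|$ be the norm of $L^2(ds\,dy)$, and let $\theta\in C_c^\infty([0,s_0))$ equal 1 near 0. The equation reads
\[
D^2u+hbDu=Qu,
\]
where $b$ is smooth and $Q$ is a tangential operator with principal symbol $q=r_s-z^2\Sigma$. Here $r_s$ is real and $r_0=r$. Set
\[
\gamma=\chi_0\big((r_s-\Sigma)/\delta^2\big),\quad\gamma_1=\chi_0\big(4(r_s-\Sigma)/\delta^2\big),\quad k=(1-\gamma_1)\sqrt q+\gamma_1,\quad K=\Op(k).
\]
Since $\Im q=2h\sigma\Sigma$, we have $\Re k\ge ch\sigma$. Also $k^2=q$ near $\supp(1-\gamma)$. At $s=0$, $\sqrt q=\kappa_-$ and $Du=-h\partial_\nu u$.

\medskip
{\it Step 1: away from the glancing set.} Let $w=\theta\Op\big((1-\gamma)(1+r)^{-1/4}\big)(D+K)u$. The equation and the symbolic calculus give $(D-K)w=hF$ with $\|F\|+\|w\|\le C_\delta M$. By the sharp G{\aa}rding inequality,
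\[
\partial_s|w|_0^2\ge-C_\delta|w|_0^2-2|F|_0|w|_0 .
\]
Integrating in $s$, we get $|w(0)|_0\le C_\delta M$. In view of \eqref{energy},
\begin{equation}\label{step1}
\big|(1-\Op(\gamma))h\partial_\nu u-\Op(\kappa_-^\delta)u\big|_{-1/2}\le C_\delta\sigma^{-1/2}[u].
\end{equation}

{\it Step 2: near the glancing set.} Now let $w=\theta\Op(\gamma)u$, so that $\|w\|\le CM$. Let $Q_\delta(s)$ be a self-adjoint operator with principal symbol $(r_s-\Sigma)\chi_0\big((r_s-\Sigma)/(4\delta^2)\big)$. Its norm is at most $C\delta^2$, and
\[
D^2w=Q_\delta w+(1-z^2)\Sigma w+hF,\qquad\|F\|\le C_\delta M .
\]
Testing with $\bar w$ gives $\|Dw\|^2\le C\delta^2M^2+Ch[u]^2\le C\delta^2\sigma^{-1}[u]^2$. Testing with $\partial_s\bar w$ and taking the real part gives
\[
|Dw(0)|_0^2\le C\delta^2[u]^2+C_\delta M^2+C\sigma\|w\|\|Dw\|\le(C\delta+C_\delta\sigma^{-1})[u]^2 .
\]
Since $Dw(0)=-\Op(\gamma)h\partial_\nu u+O_\delta(h)u$, this and \eqref{step1} prove \eqref{A}.

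\medskip
{\it Step 3: proof of \eqref{B}.} Fix an integer $J>1+1/\alpha$. Choose symbols $a_0,\dots,a_J$ with compact support in $\{r_s<\Sigma,\ 0\le s<s_0\}$ such that $a_j=1$ near $\supp a_{j+1}$ and $a_J=\chi(r)$ at $s=0$. Fix $\delta$ so small that $k=\sqrt q$ near $\supp a_0$. We have
\[
(D+hb-K)(D+K)u=\big(Q-K^2+hbK+[D,K]\big)u .
\]
As $k$ is elliptic on $\supp a_0$, we can add to $K$ a term $h\Op(k_1)$, with $k_1$ compactly supported, so that the operator on the right is $O(h^2)$ microlocally near $\supp a_0$. The functions $w_j=\Op(a_j)(D+K)u$ then satisfy
\[
(D+hb-K)w_{j+1}=hF_j,\qquad\|F_j\|\le C(\|w_j\|+hM).
\]
Since $\Re k\ge ch\sigma$, the sharp G{\aa}rding inequality yields
\[
|w_{j+1}(0)|_0^2+\sigma\|w_{j+1}\|^2\le C\sigma^{-1}\big(\|w_j\|+hM\big)^2 .
\]
Starting from $\|w_0\|\le CM$ and using $\sigma^{1-J}\le h$, we reach $|w_J(0)|_0\le ChM$. This gives \eqref{B}. \proofend

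We turn to the exterior. A function on $\mR^d\setminus\bar\Omega$ is called outgoing if it is a finite sum of terms $\partial^\beta G(\lambda)g$ with $g\in L^2(\Omega)$.

\begin{lemma}\label{lem-ext}
Let $u$ be outgoing and smooth up to $\Gamma$. Then \eqref{A} and \eqref{B} hold with the sign $+$.
\end{lemma}

\noindent{\bf Proof.} {\it Step 1: rotation of the normal variable.} For $y\in\Gamma$ and $x\in\bar\Omega$, the kernel of $G(\lambda)$ at $(y+t\nu(y),x)$ is a power of $\varrho$ times a Hankel function of $\lambda\varrho$, where
\[
\varrho^2=t^2+2t\,\nu(y)\cdot(y-x)+|y-x|^2 .
\]
By convexity the coefficients are nonnegative. For $|\arg t|\le\pi/3$, we thus have $|\varrho|\ge c|t|$ and $|\arg\varrho|\le\pi/3$. Hence $u(y+t\nu(y))$ extends holomorphically in $t$ to this sector, and is $O(|t|^{-N})$ as $t\to0$ for some $N$.

Subtract its Taylor polynomial of degree $j-1$ at $t=0$. The difference is $O(t^j)$ for real $t$. By the Phragm\'en--Lindel\"of principle it is $O(|t|^{(1-\vartheta)j-\vartheta N})$, where $\vartheta=3|\arg t|/\pi$. The same applies to derivatives. With $\zeta=e^{i\pi/4}$, it follows that
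\[
U(y,s)=u\big(y+\zeta s\nu(y)\big)
\]
is smooth on $\Gamma\times[0,\infty)$, and that $U(0)=u$ and $DU(0)=\zeta h\partial_\nu u$, where $D=h\partial_s$. Since $\varrho=t+O(1)$ and $\Im(\lambda\zeta)>0$, $U$ and its derivatives decay exponentially in $s$.

Let $W>0$ be the shape operator of $\Gamma$, and set
\[
B=(I+\zeta sW)^{-2},\qquad Y=\frac{h\nabla_\Gamma U}{1+s},\qquad\omega=\frac s{1+s}.
\]
The Helmholtz equation in normal coordinates continues to
\begin{equation}\label{scaled}
iD^2U-h^2\dive_\Gamma(B\nabla_\Gamma U)-z^2U=h(b_0DU+b_1\cdot Y),
\end{equation}
where $b_0$, $b_1$, and their $y$-derivatives are bounded. For $a\ge0$, $(1+\zeta a)^2=1+\sqrt2a+i(\sqrt2a+a^2)$. Hence
\[
|B|\le\frac C{(1+s)^2},\qquad\Re B-\Im B\ge\frac c{(1+s)^2},\qquad-\Im B\ge\frac{c\,\omega}{(1+s)^2}.
\]
Moreover, $B-I$ and its $y$-derivatives are $O(\omega)$.

\medskip
{\it Step 2: multipliers.} Let $\|\cdot\|$ be the norm of $L^2(\Gamma\times(0,\infty))$. Testing \eqref{scaled} with $\bar U$ gives
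\[
-i\|DU\|^2+h^2\iint B\nabla_\Gamma U\cdot\nabla_\Gamma\bar U-z^2\|U\|^2=O(h)\big([u]^2+\|U\|(\|DU\|+\|Y\|)\big).
\]
The real part minus the imaginary part shows that $\|DU\|^2+\|Y\|^2\le C\|U\|^2+Ch[u]^2$. The imaginary part then shows that
\[
\|DU\|^2+\|\sqrt\omega\,Y\|^2\le Ch\sigma\|U\|^2+Ch[u]^2 .
\]
Testing \eqref{scaled} with $\omega\bar U$, we obtain the same bound for $\|\sqrt\omega\,U\|^2$. For $\ell=h^{2/3}$, we have $\int_0^\ell|U|^2\le2\int_\ell^{2\ell}|U|^2+C\ell^2\int_0^{2\ell}|\partial_sU|^2$, and therefore
\[
h^{2/3}\|U\|^2\le C\big(\|DU\|^2+\|\sqrt\omega\,U\|^2\big).
\]
Since $\alpha<1/3$, the term $h\sigma\|U\|^2$ can be absorbed. We arrive at
\begin{equation}\label{Ubounds}
\|DU\|\le Ch^{1/2}[u],\qquad\|Y\|\le Ch^{1/6}[u],\qquad|U(s)|_0\le C\big(1+\sqrt{s/h}\big)[u],
\end{equation}
where the last bound follows from the first.

\medskip
{\it Step 3: freezing the coefficients.} Write \eqref{scaled} as $D^2U-i(L-z^2)U=F$. Then
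\begin{equation}\label{Fbounds}
|F|_{-1}\le C(s+h)\big(|Y|_0+|DU|_0\big),\qquad|\chi(L)F|_0\le C(s+h)|U|_0+Ch|DU|_0 .
\end{equation}
The symbol $\kappa_+^\delta$ is a function of $r$, and we may replace $\Op(\kappa_+^\delta)$ by $\kappa_+^\delta(L)$ at the cost of an error $O_\delta(h)$. Set
\[
k=-\zeta\kappa_+^\delta(L)+\delta\chi_0\big((L-1)/\delta^2\big),\qquad E=i(L-z^2)-k^2 .
\]
These are functions of $L$. They satisfy $\Re k\ge c\delta(1+L)^{1/2}$ and $|E|\le C\delta^2$, and $E=0$ where $|L-1|\ge2\delta^2$. Integrating the $s$-derivative of $e^{-sk/h}(DU+kU)$, we find
\begin{equation}\label{Duhamel}
DU(0)+kU(0)=-\frac1h\int_0^\infty e^{-sk/h}(EU+F)\,ds .
\end{equation}
The left side equals $\zeta\big(h\partial_\nu u-\kappa_+^\delta(L)u\big)+O(\delta)u$. By \eqref{Ubounds}, the contribution of $EU$ is at most
\[
\frac{C\delta^2}h\int_0^\infty e^{-c\delta s/h}\big(1+\sqrt{s/h}\big)\,ds\,[u]\le C\delta^{1/2}[u].
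\]
For the contribution of $F$, expand in eigenfunctions of $L$ and use the Cauchy--Schwarz inequality in $s$. Its norm $|\cdot|_{-1/2}$ is at most
\[
C_\delta h^{1/2}\Big(\int_0^\infty\frac{|F|_{-1}^2}{(s+h)^2}\,ds\Big)^{1/2}\le C_\delta h^{2/3}[u].
\]
This proves \eqref{A}. For \eqref{B}, fix $\delta$ such that $|r-1|\ge2\delta^2$ on $\supp\chi$, and apply $\chi(L)$ to \eqref{Duhamel}. The terms $O(\delta)u$ and $EU$ disappear. By \eqref{Ubounds} and \eqref{Fbounds}, the remaining integral is bounded by
\[
\frac Ch\int_0^\infty e^{-cs/h}\Big((s+h)\big(1+\sqrt{s/h}\big)[u]+h|DU|_0\Big)ds\le Ch[u],
\]
as required. \proofend

We can now compare the two relations.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm1}.} We have $\kappa_-^2-\kappa_+^2=z^2(1-\Sigma_-)\ne0$, and $\kappa_--\kappa_+\sim2\sqrt r$ as $r\to\infty$. Since $|\kappa_\pm^\delta-\kappa_\pm|\le C\delta$, it follows that
\begin{equation}\label{elliptic}
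|\kappa_-^\delta-\kappa_+^\delta|\ge c(1+r)^{1/2},
\end{equation}
with $c$ independent of small $\delta$.

Let $f\in C_c^\infty(\Omega)$, and assume first that $\lambda$ is not a resonance. Set
\[
u_-=R(\lambda)f-R(-\lambda)f\ \text{ in }\Omega,\qquad u_+=R(\lambda)f\ \text{ in }\mR^d\setminus\bar\Omega .
\]
Both functions are smooth up to $\Gamma$ by the regularity theory for transmission problems \cite[Chapter 4]{McLean}. The first solves the homogeneous equation, and the second is outgoing by \eqref{LS}. Let $\cC=[u_-]+[u_+]$. Since $-\lambda$ lies in the upper half plane,
\[
\cJ:=[u_--u_+]=[R(-\lambda)f]\le\tau^C\|f\|_{L^2}.
\]
Subtracting the two estimates \eqref{A}, we get
\[
\big|\Op(\kappa_-^\delta-\kappa_+^\delta)u_-\big|_{-1/2}\le C\cJ+C\delta^{1/2}\cC .
\]
By \eqref{elliptic}, the same bound holds for $|u_\pm|_{1/2}$. By \eqref{A} again, it holds for $\cC$. Fixing $\delta$ small, we obtain $\cC\le C\cJ$, and \eqref{energy} gives \eqref{curve}. A bound which holds off the resonances excludes poles on the curve, so \eqref{curve} holds for all large $\tau$.

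Let $X$ be the space of Proposition~\ref{pro-red} which corresponds to i) or ii). The norms of $H^2(\mR^d)$ and $L^2$ are equivalent on $X$. By Rellich's theorem, $X$ has finite dimension. If $X\ne\{0\}$, it contains an eigenfunction of $P$. This function has compact support and satisfies $|\Delta f|\le C|f|$, which contradicts unique continuation. Hence $X=\{0\}$, and the density follows by duality. \proofend

\section{On the case of a convex body for the Maxwell equations - Proof of Theorem~\ref{thm2}}\label{sect-M}

We apply Lemmas~\ref{lem-int} and \ref{lem-ext} to the Cartesian components of the magnetic field. The new difficulty is that one polarization is not reflected at the Brewster angle, so the Cauchy problem is not elliptic there. The imaginary part of the frequency compensates for this, thanks to \eqref{B}. For a field $g$ on $\Gamma$, we write $g=g_T+g_\nu\nu$ with $g_T$ tangential.

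\begin{lemma}\label{lem-max}
Let $H_-$ and $H_+$ be divergence free fields whose components satisfy the assumptions of Lemma~\ref{lem-int}, with $\Sigma=\eps$, and of Lemma~\ref{lem-ext}, respectively. Set $\cC=[H_-]+[H_+]$ and
\[
\cJ=|H_--H_+|_{1/2}+\big|\nu\times(\eps^{-1}h\curl H_--h\curl H_+)\big|_{-1/2}.
\]
Then $\cC\le Ch^{-1}\cJ$ for small $h$.
\end{lemma}

\noindent{\bf Proof.} Let $g=H_-|_\Gamma$ and $p_\pm=h\partial_\nu H_\pm$. On $\Gamma$, any field $H$ satisfies
\[
\dive H=(\partial_\nu H)_\nu+\sum_j(\nabla_\Gamma H_j)_j,\qquad\nu\times\curl H=\sum_j\nu_j\nabla_\Gamma H_j-(\partial_\nu H)_T .
\]
Consequently,
\begin{align}
\big|(p_--p_+)_\nu\big|_{-1/2}&\le C\cJ,\label{normal}\\
\big|(\eps^{-1}p_--p_+)_T-(\eps^{-1}-1)h\nabla_\Gamma g_\nu\big|_{-1/2}&\le C\cJ+Ch\,\cC .\label{tangent}
\end{align}
All the symbols below are functions of $r$. We quantize them as functions of $L$, acting componentwise. They commute with multiplication by $\nu$ up to $h$ times an operator of one order less. Put $\beta=\eps^{-1}\kappa_--\kappa_+$. Then
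\begin{equation}\label{Brewster}
\beta\,(\eps^{-1}\kappa_-+\kappa_+)=-(1-\eps^{-2})(r-z^2r_B),\qquad r_B=\frac\eps{1+\eps}<1 .
\end{equation}
Choose $\chi,\tilde\chi\in C_c^\infty((0,1))$ with $\chi=1$ near $r_B$ and $\tilde\chi=1$ near $\supp\chi$.

From \eqref{A}, \eqref{elliptic}, and \eqref{normal}, we get $|g_\nu|_{1/2}\le C\cJ+C\delta^{1/2}\cC$. By \eqref{A} and \eqref{tangent}, the same bound holds for $|(\eps^{-1}\kappa_-^\delta-\kappa_+^\delta)(L)g_T|_{-1/2}$. On $\supp(1-\chi)$ this symbol has modulus at least $c(1+r)^{1/2}$, by \eqref{Brewster} and because $\beta\sim(1+\eps^{-1})\sqrt r$ at infinity. Using \eqref{A} to bound $p_\pm$ and fixing $\delta$ small, we obtain
\begin{equation}\label{reduce}
\cC\le C\cJ+C|\chi(L)g_T|_0 .
\end{equation}

We repeat the argument with \eqref{B} in place of \eqref{A}. First, \eqref{normal} gives $|\tilde\chi(L)g_\nu|_0\le C\cJ+Ch\,\cC$. The same bound follows for $|\chi(L)h\nabla_\Gamma g_\nu|_0$ and then, by \eqref{tangent}, for $|\beta(L)\chi(L)g_T|_0$. Since $\Im z^2=-2h\sigma$, \eqref{Brewster} shows that $|\beta|\ge ch\sigma$ on $\supp\chi$. Hence
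\[
|\chi(L)g_T|_0\le C(h\sigma)^{-1}\cJ+C\sigma^{-1}\cC .
\]
Insert this in \eqref{reduce} and absorb the last term. \proofend

\noindent{\bf Proof of Theorem~\ref{thm2}.} Let $f\in[C_c^\infty(\Omega)]^3$, and suppose that $\lambda=\tau-i\tau^\alpha$ is not a resonance. Set $E=R(\lambda)f$ and $E'=R(-\lambda)f$, and define
\[
H_-=\curl(E-E')\ \text{ in }\Omega,\qquad H_+=\curl E\ \text{ in }\mR^3\setminus\bar\Omega .
\]
These fields are smooth up to $\Gamma$ \cite{Weber}, and $H_+$ is outgoing by \eqref{LS}. Thus Lemma~\ref{lem-max} applies. The fields $\curl E$ and $\curl E'$ belong to $H^1_{loc}(\mR^3)$, since they are divergence free and have their curl in $L^2_{loc}$. The tangential traces of $E$ are continuous across $\Gamma$. Therefore, on $\Gamma$,
\[
H_--H_+=-\curl E',\qquad\nu\times(\eps^{-1}\curl H_--\curl H_+)=-\lambda^2\,\nu\times E' .
\]
The spectral theorem and the trace theorems give $\cJ\le\tau^C\|f\|_{L^2}$. Since $E=E'+(\eps\lambda^2)^{-1}\curl H_-$ in $\Omega$, Lemma~\ref{lem-max} and \eqref{energy} yield \eqref{curve}, as in Section~\ref{sect-H}.

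Now let $f\in\cN(Z)$. By Proposition~\ref{pro-red}, all the fields $P^jf$ are supported in $\bar\Omega$, and $\|P^jf\|_{L^2}\le C^j\|f\|_{L^2}$. The field $F=Pf=\eps^{-1}\curl\curl f$ is divergence free in $\mR^3$, so $P^jF=(-\eps^{-1}\Delta)^jF$. Thus both $F$ and its Fourier transform have compact support, and $F=0$. It follows that $\curl f=0$ in $\mR^3$. Since the exterior is connected, $f=\nabla p$ with $p\in H^1_0(\Omega)$. So $f$ annihilates every field which is divergence free in $\Omega$, and by duality these fields lie in the closure of $\cR(Z)$.

Conversely, for every $g\in L^2_{comp}$, the function $\dive(\Sigma R(\lambda)g)=-\lambda^{-2}\dive(\Sigma g)$ has no pole in $Z$. Hence the elements of $\cR(Z)$ are divergence free in $\Omega$. \proofend

\section{On the case of a large index - Proof of Theorem~\ref{thm3}}\label{sect-large}

Here $\sigma$ and $\cB$ are fixed by \eqref{NT}, $\Sigma=n\Sigma_0$ in $\Omega$ with $n$ large, and constants $C$ do not depend on $n$. We use Rellich multipliers; see Moiola and Spence \cite{MS} for their use in transmission problems with a contrast of the opposite sign. Since $\Gamma$ is Lipschitz, there is a smooth real vector field $V$ with $V\cdot\nu\ge1$ a.e.\ on $\Gamma$. We take it compactly supported in $\cB$, in a neighborhood of $\Gamma$ where $\Sigma_0$ is Lipschitz.

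The first lemma shows that a large contrast makes the traces small.

\begin{lemma}\label{lem-trace}
For $f\in L^2(\mR^d)$,
\[
\sup_{\Im\lambda=\sigma}\|\lambda R(\lambda)f\|_{L^2(\Gamma)}^2+\int_{\Im\lambda=\sigma}\|\lambda R(\lambda)f\|_{L^2(\Gamma)}^2\,|d\lambda|\le Cn^{-1/2}\|f\|_\Sigma^2 .
\]
\end{lemma}

\noindent{\bf Proof.} By density we may assume that $f$ is in the domain of every power of $P$. Let $w$ solve $\Sigma w_{tt}=\Delta w$ with $w(0)=0$ and $w_t(0)=f$. Then $\|w_t\|_\Sigma^2+\|\nabla w\|_{L^2}^2=\|f\|_\Sigma^2$. The function
\[
I(t)=2\Re\int_{\mR^d}\Sigma w_t\,V\cdot\nabla\bar w
\]
is therefore bounded by $Cn^{1/2}\|f\|_\Sigma^2$. On each side of $\Gamma$ we have $|\dive(\Sigma V)|\le C\Sigma$. Integration by parts gives
\[
I'(t)=2\Re\int\Delta w\,V\cdot\nabla\bar w+\int\Sigma V\cdot\nabla|w_t|^2=\int_\Gamma(\Sigma-1)(V\cdot\nu)|w_t|^2+O(\|f\|_\Sigma^2).
\]
Hence $\int_T^{T+1}\|w_t\|_{L^2(\Gamma)}^2\,dt\le Cn^{-1/2}\|f\|_\Sigma^2$ for every $T$. Finally,
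\[
-i\lambda R(\lambda)f=\int_0^\infty e^{i\lambda t}w_t\,dt,
\]
and we conclude by the Cauchy--Schwarz inequality and Plancherel's theorem. \proofend

The second lemma controls an exterior solution by its trace.

\begin{lemma}\label{lem-Dir}
Let $\Im\lambda=\pm\sigma$ and $u=G(\lambda)g$ with $g\in L^2(\Omega)$. Then $\|u\|_{L^2(\cB\setminus\Omega)}\le C\|u\|_{L^2(\Gamma)}$.
\end{lemma}

\noindent{\bf Proof.} Let $F\in L^2(\cB\setminus\Omega)$ and $w=R_D(\lambda)F$. By \eqref{NT} or the spectral theorem, followed by Caccioppoli's inequality,
\[
|\lambda|\|w\|_{L^2(\cB\setminus\Omega)}+\|\nabla w\|_{L^2(\supp V\setminus\Omega)}\le C\|F\|_{L^2}.
\]
Since $w=0$ on $\Gamma$, the Rellich inequality in Lipschitz domains \cite[Chapter 5]{Necas} gives $\partial_\nu w\in L^2(\Gamma)$ and
\[
\int_\Gamma|\partial_\nu w|^2\le C\int_{\supp V\setminus\Omega}|\nabla w|^2+2\Big|\Re\int_{\cB\setminus\Omega}(F+\lambda^2w)\,V\cdot\nabla\bar w\Big| .
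\]
We integrate by parts in the term with $\Re\lambda^2$ and use $|\Im\lambda^2|\le2\sigma|\lambda|$ in the other one. This gives $\|\partial_\nu w\|_{L^2(\Gamma)}\le C\|F\|_{L^2}$. Green's formula $\int_{\cB\setminus\Omega}uF=\int_\Gamma u\,\partial_\nu w$ holds for $\Im\lambda>0$ and extends by analytic continuation. The lemma follows by duality. \proofend

\noindent{\bf Proof of Theorem~\ref{thm3}.} Let $Z=\{|\Im\lambda|\le\sigma\}$ and $f\in\cN(Z)$. Set $v=v(\lambda)=R(\lambda)f-R(-\lambda)f$, so that $Pv=\lambda^2v$ in $\mR^d$. Fix $\chi\in C_c^\infty(\cB)$ equal to 1 near $\bar\Omega$. For $\Im\lambda=-\sigma$, we have
\[
\chi v=R(-\lambda)F,\qquad F=-[\Delta,\chi]v,
\]
and $F$ is supported in $\cB\setminus\bar\Omega$. By \eqref{LS}, Lemma~\ref{lem-Dir} applies to $R(\pm\lambda)f$. Using Caccioppoli's inequality, Lemma~\ref{lem-Dir}, and Lemma~\ref{lem-trace} in turn, we get
\begin{align*}
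\|F\|_{L^2}\le C|\lambda|\|v\|_{L^2(\cB\setminus\Omega)}&\le C\|\lambda v\|_{L^2(\Gamma)}+C\|\lambda R(-\lambda)f\|_{L^2(\Gamma)}\\
&\le Cn^{-1/4}\|F\|_{L^2}+C\|\lambda R(-\lambda)f\|_{L^2(\Gamma)} .
\end{align*}
For large $n$, it follows that $\|F\|_{L^2}\le C\|\lambda R(-\lambda)f\|_{L^2(\Gamma)}$. In particular, $\|R(\lambda)f\|_{L^2(\Omega)}$ is bounded on $\Im\lambda=-\sigma$. By Lemma~\ref{lem-PL}, it is polynomially bounded in $Z$.

By the symmetry of the resolvent, $\langle v,f\rangle_\Sigma=\int F\,R(-\lambda)\bar f$. Another application of Lemma~\ref{lem-Dir} gives
\begin{equation}\label{pairing}
|\lambda\langle v(\lambda),f\rangle_\Sigma|\le C\|\lambda R(-\lambda)f\|_{L^2(\Gamma)}\|\lambda R(-\lambda)\bar f\|_{L^2(\Gamma)}\quad\text{for }\Im\lambda=-\sigma .
\end{equation}
For $\eta>0$, Stone's formula reads
\[
\langle e^{-\eta P}f,f\rangle_\Sigma=\frac1{2\pi i}\int_\mR e^{-\eta\lambda^2}\lambda\langle v(\lambda),f\rangle_\Sigma\,d\lambda .
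\]
The integrand is holomorphic and rapidly decreasing in $Z$, so the contour can be moved to $\Im\lambda=-\sigma$. Letting $\eta\to0$, we obtain from \eqref{pairing} and Lemma~\ref{lem-trace} that
\[
\|f\|_\Sigma^2\le Cn^{-1/2}\|f\|_\Sigma^2 .
\]
Thus $\cN(Z)=\{0\}$ for large $n$, and $\cR(Z)$ is dense in $L^2(\Omega)$. \proofend

\end{document}
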